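\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}

\title{Hypergraph Counting and Removal in the Classical Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a hypergraph counting lemma, with polynomial bounds, for the flags of every finite classical building. A removal lemma and a dense model theorem follow. All constants depend only on the rank, and the usual dense theory is the case of a product of projective lines. For every $k$ and $\gamma>0$ this gives explicit $k$-uniform hypergraphs with $n$ vertices and maximum degree at most $n^\gamma$ in which all three results hold. Random hypergraphs need degree about $n^{k-1-1/k}$ or more.
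\end{abstract}

\section{Introduction}

The regularity method has been transferred to many sparse ambient hypergraphs, nearly always by using their resemblance to a random hypergraph. In this paper we transfer it, in every uniformity, to the flag complexes of finite projective and polar spaces. These can be far sparser than any random hypergraph in which the method works. What replaces randomness is a way of contracting a flag to a generic point, one vertex at a time.

\subsection{What is Hypergraph Removal in a Building?}

The hypergraph removal lemma \cite{Gow,NRS,RS} says that a $k$-uniform hypergraph with few copies of a fixed hypergraph can be made free of them by deleting few edges. Its relative versions concern sub-hypergraphs of a sparse $\Gamma$, with copies and edges counted as proportions of those in $\Gamma$.

For random $\Gamma$ the theory holds down to a natural threshold \cite{CG}; see \cite{Con} for a survey. For cliques this threshold requires degrees of order at least $n^{k-1-1/k}$. For deterministic $\Gamma$, Conlon, Fox and Zhao \cite{CFZ} assume that certain blow-ups occur as often as in a random hypergraph. Towsner \cite{Tow} assumes that the uniform measures on copies of small hypergraphs satisfy Fubini's theorem. Both hypotheses supply the boxes on which the Gowers norms are defined. There are also results for $5$-cycles in $C_4$-free graphs \cite{CFSZ}, and for a tight $7$-cycle minus an edge in $3$-graphs with $C_4$-free links \cite{BRRS}.

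Our basic example is the set $X$ of complete flags $x_1\subset\dots\subset x_\rho$ in $\F_q^{\rho+1}$, where $\dim x_i=i$. Its set of \emph{types} is $T=\{1,\dots,\rho\}$, and $\rho$ is its \emph{rank}. For $I\subseteq T$, let $X_I$ be the set of partial flags $x_I=(x_i)_{i\in I}$. We regard these as the edges of type $I$ in a $\rho$-partite complex. The graph $X_{\{1,2\}}$ of points and lines has no $4$-cycles, so it has no nondegenerate boxes at all.

By a \emph{classical building} we mean a product of such flag complexes and of their symplectic, unitary and orthogonal analogs, over a single field $\F_q$. Section \ref{families} gives the definition.

\begin{theorem}[Removal]\label{removal}
For every $\rho$ and $\epsilon>0$ there is a $\delta>0$ with the following property. Let $X$ be a classical building of rank $\rho$, let $K$ be a family of subsets of $V\subseteq T$, and let $A_I\subseteq X_I$ for $I\in K$. Suppose that fewer than $\delta|X_V|$ elements $x\in X_V$ have $x_I\in A_I$ for all $I\in K$. Then there are sets $L_I$ with $|L_I|\le\epsilon|X_I|$ such that no $x\in X_V$ has $x_I\in A_I\setminus L_I$ for all $I\in K$.
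\end{theorem}

A product of projective lines is a complete partite complex, so this contains the dense removal lemma.

Sparse hypergraphs satisfying removal alone are easy to find: a disjoint union of cliques is one. The real content is the counting lemma, which fails for such a union. For nonempty $J\subseteq T$, the \emph{cut norm} of $f:X_J\to\mathbb R$ is
\[
\|f\|_J=\max\Big|\E\, f(x_J)\prod_{j\in J}g_j(x_{J\setminus\{j\}})\Big|,
\]
where $x$ is uniform in $X$ and the $g_j$ take values in $[-1,1]$.

\begin{theorem}[Counting]\label{counting}
For every $\rho$ there are $C,c>0$ with the following property. Let $X$ be a classical building of rank $\rho$ over $\F_q$ and let $\emptyset\ne J\subseteq T$. For all $f:X_J\to[-1,1]$ and $g_j:X_{T\setminus\{j\}}\to[-1,1]$,
\[
\Big|\E\, f(x_J)\prod_{j\in J}g_j(x_{T\setminus\{j\}})\Big|\le C\,\big(\|f\|_J+q^{-1}\big)^c .
\]
\end{theorem}

By telescoping, two weighted $k$-uniform hypergraphs on $X$ that are close in cut norm have nearly the same density of every pattern on $T$. In fact every statistic of such patterns is also a statistic of a dense hypergraph.

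\begin{theorem}[Dense models]\label{model}
For every $\rho$, $m$ and $\epsilon>0$ there are $M$ and $q_0$ with the following property. Let $X$ be a classical building of rank $\rho$ over $\F_q$ with $q\ge q_0$, and let $c_I:X_I\to[m]$ be colorings, for $\emptyset\ne I\subseteq T$. Then there are colorings $c'_I:[M]^I\to[m]$ such that, for uniform $x\in X$ and $a\in[M]^T$, the laws of $(c_I(x_I))_I$ and $(c'_I(a_I))_I$ are within $\epsilon$ in total variation.
\end{theorem}

These theorems apply to very sparse hypergraphs. Fix $2\le k<v$ and $\gamma>0$, and choose $d>v$ with $(2d+1)v\le\gamma(d^2-v^2)$. Take the flags of $\F_q^{2d}$, let $V=\{d+1,\dots,d+v\}$, and let $\Gamma$ be the $v$-partite $k$-graph whose edge classes are the $X_I$ with $I\in\binom Vk$. Its copies of $K_v^{(k)}$ are exactly the elements of $X_V$. It has $n\ge q^{d^2-v^2}$ vertices. Starting from one member of a flag in $X_V$, each further member is specified by a vector or a linear functional, so every degree is at most $2^vq^{2dv}\le n^\gamma$. This gives:

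\begin{cor}\label{sparse}
For all $2\le k<v$ and $\gamma>0$ there are explicit $v$-partite $k$-graphs, with $n\to\infty$ vertices and maximum degree at most $n^\gamma$, in which the counting lemma, the removal lemma and the dense model theorem hold for $K_v^{(k)}$. Densities are measured in each edge class separately.
\end{cor}

To our knowledge, for $k\ge3$ no counting lemma for cliques was known at any density below the random threshold.

\subsection{The Geometric Approach}

The closest earlier results are topological. Gromov \cite{Gro} and Lubotzky, Meshulam and Mozes \cite{LMM} proved that spherical buildings are coboundary expanders: a cochain whose coboundary vanishes on \emph{almost all} faces is close to a coboundary. Hopkins and Ray \cite{HR} used flags with dimensions in a narrow window, as in Corollary \ref{sparse}, to build coboundary expanders of subpolynomial degree. Low-soundness agreement testing has been related to covers and to one-dimensional coboundary expansion in \cite{BM,DD2}.

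Theorem \ref{counting} is a low-soundness statement in every dimension. Suppose functions $f_j:X_{V\setminus\{j\}}\to\{\pm1\}$, for $j\in V$, have product $1$ on a proportion $\frac12+\epsilon$ of $X_V$. Then each $f_j$ agrees with some coboundary on a proportion $\frac12+\epsilon^{O_\rho(1)}$ of its domain, provided $q\ge\epsilon^{-O_\rho(1)}$. Indeed, the maximum defining the cut norm is attained by $\pm1$-valued functions.

Here is the idea for triangles. Let $f$ be a function of a point $x_1$ and a line $x_2$, and suppose that $f(x_1,x_2)g(x_1,y)h(x_2,y)$ has large mean, where $y\supset x_2$ is a plane. Two applications of Cauchy--Schwarz extend the triangle to a chain of three:
\[
(x_1,\,x_2,\,x_2+p),\qquad (x_1,\,x_1+p,\,x_2+p),\qquad (p,\,x_1+p,\,x_2+p).
\]
The functions on the two interior edges disappear, and the point $p$ is nearly independent of $(x_1,x_2)$. Once $p$ is fixed, each outer edge other than $(x_1,x_2)$ depends on only one of $x_1,x_2$. So $f$ has large cut norm.

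This works only for special $J$. The second ingredient is an exchange lemma: if Theorem \ref{counting} holds in all links, then one $J$ of each size suffices.

Several ideas are borrowed. The map $x\mapsto x+p$ is the standard homotopy for the Solomon--Tits theorem. Replacing a function by its dual function is the device behind densification \cite{CFZ} and degree lowering \cite{PP}. Reducing to a convenient set of types by means of links has a counterpart in the color restriction method of Dikstein and Dinur \cite{DD1}.

\subsection{Outline and Comparison to \textit{An Analytic Approach to Sparse Hypergraphs} \cite{Tow}}

Section \ref{families} describes the buildings. Section \ref{algebras} introduces the $\sigma$-algebras of an ultraproduct and the notion of a measure having regularity, both taken from \cite{Tow}. Section \ref{hypergraph} derives removal and dense models from regularity. The arguments there are known in substance \cite{Tao,ES,Tow}, and we include them to keep the paper self-contained.

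The new work is the proof of regularity. In \cite{Tow} this rests on the Fubini property and the Gowers seminorms, and the paper closes by asking about weaker hypotheses under which that property is lost. Our measures lack it, so we work directly with cut seminorms. Section \ref{seminorms} proves the exchange lemma, Section \ref{galleries} constructs the chains of simplices, and Section \ref{characteristic} completes the proofs. Sections \ref{seminorms} and \ref{galleries} are finitary and do not depend on Sections \ref{algebras} and \ref{hypergraph}.

\section{Notation}\label{notation}

For a tuple $x=(x_t)_{t\in T}$ and $I\subseteq T$, we write $x_I$ for its restriction. We abbreviate $I\cup\{t\}$ to $I+t$ and $I\setminus\{t\}$ to $I-t$. A \emph{point} is a one-dimensional subspace. A function is \emph{bounded} if its values lie in $[-1,1]$.

Implicit constants depend only on the rank. For $\alpha,\beta\in[0,1]$, we write $\alpha\preceq\beta$ if $\alpha\le C(\beta+q^{-1})^c$ for such constants $C$ and $0<c\le1$. This relation is transitive, and by Jensen's inequality it is preserved by averaging. It holds whenever $\alpha^2\le\beta+O(q^{-1/2})$.

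\section{Families of Flags}\label{families}

A \emph{polar space} is a finite-dimensional space $W$ over $\F_q$ with a nondegenerate alternating or Hermitian form, or with a quadratic form whose bilinear form is nondegenerate. (Odd-dimensional quadrics in characteristic $2$ have the same geometry as symplectic spaces.) A subspace is \emph{singular} if the form vanishes on it. The \emph{index} $n$ is the largest dimension of a singular subspace. We call $W$ \emph{hyperbolic} if the form is quadratic and $\dim W=2n$.

In a hyperbolic space the singular $n$-spaces fall into two families, labeled $+$ and $-$. Each singular $(n-1)$-space lies in exactly one member of each family. For these and the other standard facts in this section, see \cite{Tay}.

\begin{definition}
A \emph{factor} is one of the following sets of tuples.
\begin{itemize}
\item \emph{Projective:} the flags $x_1\subset\dots\subset x_n$ in $\F_q^{n+1}$, with $\dim x_i=i$.
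\item \emph{Polar:} the flags $x_1\subset\dots\subset x_n$ of singular subspaces in a polar space of index $n$. If the space is hyperbolic, the flag stops at $x_{n-1}$.
\item \emph{Oriflamme:} the tuples $(x_1,\dots,x_{n-2},x_+,x_-)$ obtained from the flags of a hyperbolic polar factor of index $n\ge4$ by replacing $x_{n-1}$ with the two singular $n$-spaces containing it. Thus $x_{n-1}=x_+\cap x_-$.
\end{itemize}
A \emph{classical building} is a product $X$ of factors over one field. Its set of types $T$ is the disjoint union of the coordinate sets of the factors, and its rank is $|T|$. The elements of $X_I=\{x_I: x\in X\}$ are its \emph{faces} of type $I$.
\end{definition}

This includes all types $A_n,B_n,C_n,D_n$. The truncated hyperbolic factor is allowed because it is useful in the induction. We need three facts.

First, a uniform element of $X$ restricts to a uniform element of $X_I$. To \emph{resample} a coordinate of $x\in X_V$ is to choose a uniform element of $X_V$ agreeing with $x$ in the other coordinates, using fresh randomness. This preserves the uniform measure.

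Second, the \emph{link} $\{x_{T-t}: x\in X,\ x_t=u\}$ of a vertex $u$ is a classical building of rank $|T|-1$. The subspaces below $u$ form a projective factor. Those above $u$ form the geometry of $W/u$ or of $u^\perp/u$. The oriflamme construction in index $2$ gives two projective lines, and in index $3$ it gives the flags of $\F_q^4$. The link of $x_\pm$ is the projective factor of $x_\pm$.

Third, a polar space of index $n\ge1$ has $(q^{n+e-1}+1)(q^n-1)/(q-1)$ singular points. Here $e\in\{0,\frac12,1,\frac32,2\}$ depends on the form and vanishes only in the hyperbolic case. Exactly $q^{2n+e-2}$ of these points are not orthogonal to a given one. This gives:

\begin{lemma}\label{generic}
In a polar space of positive index, other than the hyperbolic space of index $1$, a uniform singular point is orthogonal to a given singular point with probability $O(q^{-1/2})$.
\end{lemma}

\section{$\sigma$-Algebras}\label{algebras}

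Let $X^{(1)},X^{(2)},\dots$ be classical buildings with the same type set $T$, over fields of sizes $q_n\to\infty$. Let $\mathbf X$ be their ultraproduct along a nonprincipal ultrafilter. Let $\mu$ be the Loeb measure obtained from the uniform measures; see \cite{ES} for the construction.

For $I\subseteq T$, let $\B^0_I$ be the Boolean algebra of internal sets that depend only on $x_I$. These are the ultraproducts of sets $\{x: x_I\in B_n\}$. A \emph{down-set} is a nonempty family $\I$ of subsets of $T$ that is closed under taking subsets. We let $\B^0_\I$ be the Boolean algebra generated by the $\B^0_I$ with $I\in\I$. The generated $\sigma$-algebras are $\B_I$ and $\B_\I$. We write ${<}J$ for the down-set of proper subsets of $J$.

\begin{definition}
The measure $\mu$ \emph{has regularity} if, for every nonempty $J\subseteq T$, the $\sigma$-algebras $\B_J$ and $\bigvee_{j\in J}\B_{T-j}$ are conditionally independent over $\B_{<J}$.
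\end{definition}

If a down-set $\I$ does not contain $J$, then $\B_\I\subseteq\bigvee_{j\in J}\B_{T-j}$. So regularity makes $\B_J$ conditionally independent of every such $\B_\I$ over $\B_{<J}$.

\section{Hypergraph Removal}\label{hypergraph}

The following is Tao's uniform intersection property \cite{Tao}, and the proof is a version of his.

\begin{theorem}\label{uip}
Suppose $\mu$ has regularity. Let $\I_1,\dots,\I_m$ be down-sets, and let $E_t\in\B_{\I_t}$ satisfy $\mu(\bigcap_tE_t)=0$. For every $\epsilon>0$ there are $F_t\in\B^0_{\I_t}$ with $\mu(E_t\setminus F_t)<\epsilon$ and $\bigcap_tF_t=\emptyset$.
\end{theorem}

\begin{proof}
We induct on the size of $\D=\bigcup_t\I_t$, for all $m$ and $\epsilon$ at once. If $\D=\{\emptyset\}$, each $E_t$ is $\emptyset$ or $\mathbf X$, and we take $F_t=E_t$.

Otherwise let $J$ be maximal in $\D$. Put $\D'=\D\setminus\{J\}$ and $\I'_t=\I_t\setminus\{J\}$, and call $t$ \emph{active} if $J\in\I_t$. Choose a finite partition $\cP\subseteq\B^0_J$ so fine that, for each active $t$, the function
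\[
\phi_t=\E(1_{E_t}\mid\B_{\I'_t}\vee\cP)
\]
is within $\epsilon/2m$ of $1_{E_t}$ in $L^1$. Let $E'_t=\{\phi_t>1-1/m\}$ for active $t$, and $E'_t=E_t$ otherwise. Then $\mu(E_t\setminus E'_t)<\epsilon/2$.

For active $t$ we have $\B_{\I_t}=\B_J\vee\B_{\I'_t}$ and $\B_{<J}\subseteq\B_{\I'_t}\subseteq\B_{\D'}$. Regularity therefore gives $\phi_t=\E(1_{E_t}\mid\B_{\D'}\vee\cP)$. By the union bound, the conditional probability of $\bigcap_tE_t$ given $\B_{\D'}\vee\cP$ is positive on $\bigcap_tE'_t$. So $\bigcap_tE'_t$ is null.

Fix $P\in\cP$ and write $E'_t\cap P=E_{t,P}\cap P$ with $E_{t,P}\in\B_{\I'_t}$. For inactive $t$ take $E_{t,P}=E_t$. Let $P^*=\{\E(1_P\mid\B_{<J})>0\}$, which contains $P$ up to a null set. By regularity again,
\[
0=\int 1_P\prod_t1_{E_{t,P}}\,d\mu=\int\E(1_P\mid\B_{<J})\prod_t1_{E_{t,P}}\,d\mu ,
\]
so $P^*\cap\bigcap_tE_{t,P}$ is null. The inductive hypothesis gives $F_P\in\B^0_{<J}$ and $F_{t,P}\in\B^0_{\I'_t}$ with $F_P\cap\bigcap_tF_{t,P}=\emptyset$, such that $\mu(P^*\setminus F_P)$ and each $\mu(E_{t,P}\setminus F_{t,P})$ are less than $\epsilon/4|\cP|$. Set
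\[
F_t=\bigcup_{P}(P\cap F_P\cap F_{t,P})\ \text{ for active }t,\qquad F_t=\bigcap_PF_{t,P}\ \text{ otherwise}.
\]
Then $\mu(E_t\setminus F_t)<\epsilon$. Some $t$ is active, so an element of $\bigcap_tF_t$ lying in $P$ would lie in $F_P\cap\bigcap_tF_{t,P}$. Hence $\bigcap_tF_t=\emptyset$.
\end{proof}

Dense models come from the usual Aldous--Hoover sampling construction; compare \cite{ES}.

\begin{lemma}\label{sampling}
Suppose $\mu$ has regularity, and let $c_I:\mathbf X\to[m]$ be $\B_I$-measurable for $\emptyset\ne I\subseteq T$. For every $M$ there are $c'_I:[M]^I\to[m]$ such that the laws of $(c_I)_I$ and $(c'_I(a_I))_I$ are within $m^{2^{\rho}}\sqrt{\rho/M}$ in total variation. Here $\rho=|T|$ and $a$ is uniform in $[M]^T$.
\end{lemma}

\begin{proof}
We choose $\B_J$-measurable variables $\eta_J\in\{0,1\}^{\mathbb N}$, in decreasing order of $|J|$, with two properties. First, $\eta_J$ determines $c_J$. Second, the conditional law of $\eta_J$ given $\B_{<J}$ is a Borel function $\kappa_J$ of $(\eta_I)_{\emptyset\ne I\subsetneq J}$. This is possible because that conditional law is measurable with respect to countably many sets from the $\B_I$ with $I\subsetneq J$, whose indicators we include in the corresponding $\eta_I$.

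Now list the sets $J$ in increasing order of size. By regularity, the law of $\eta_J$ given all earlier variables is $\kappa_J$. In the same order, sample a value $\eta_J(b)$ for each $b\in[M]^J$, independently given the earlier samples, from the law $\kappa_J((\eta_I(b_I))_I)$. Let $c'_J(b)$ be the color it determines.

For each $a\in[M]^T$, the family $(c'_I(a_I))_I$ has the law of $(c_I)_I$. The families at $a$ and $a'$ are independent if $a$ and $a'$ differ in every coordinate. So the frequency of each color pattern has the correct mean and has variance at most $\rho/M$. There are at most $m^{2^\rho}$ patterns, so some outcome satisfies the bound.
\end{proof}

\section{Cut Seminorms}\label{seminorms}

Fix a classical building $X$.

\begin{definition}
For disjoint $J,S\subseteq T$ with $J\ne\emptyset$, and $f:X_J\to\mathbb R$, let
\[
\|f\|_{J,S}=\max\Big|\E\, f(x_J)\prod_{j\in J}g_j(x_{(J\cup S)-j})\Big|,
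\]
with the maximum taken over bounded $g_j$. We write $\|f\|_{J,t}$ when $S=\{t\}$. We call $J$ \emph{characteristic} if $\|f\|_{J,T\setminus J}\preceq\|f\|_J$ for all bounded $f$.
\end{definition}

These seminorms increase with $S$, and $\|f\|_{J,\emptyset}=\|f\|_J$. Theorem \ref{counting} says that every nonempty $J$ is characteristic. We prove it by induction on the rank. \emph{In this section and the next, we assume it for all buildings of smaller rank than $X$.}

\begin{lemma}\label{link}
If $t\notin J$ and $f$ is bounded, then $\|f\|_{J,T\setminus J}\preceq\|f\|_{J,t}$. So $J$ is characteristic as soon as $\|f\|_{J,t}\preceq\|f\|_J$ holds for one $t\notin J$ and all bounded $f$.
\end{lemma}

\begin{proof}
Let a superscript $u$ denote a seminorm computed in the link of a vertex $u$ of type $t$. The functions $g_j$, and their signs, may be chosen separately for each value of $x_t$. Hence $\|f\|_{J,S+t}=\E_u\|f\|^u_{J,S}$. Apply Theorem \ref{counting} in each link and average.
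\end{proof}

\begin{lemma}[Exchange]\label{exchange}
If $J$ is characteristic, $s\in J$ and $t\notin J$, then $J'=J+t-s$ is characteristic.
\end{lemma}

\begin{proof}
Put $V=J+t$ and $K=J-s$, so that $J'=K+t=V-s$. Let $f$ be a bounded function on $X_{J'}$, and choose bounded functions with
\[
\alpha:=\|f\|_{J',s}=\Big|\E\, g_t(x_J)\,G\Big|,\qquad G=f(x_{V-s})\prod_{j\in K}g_j(x_{V-j}).
\]
Let $D=\E(G\mid x_J)$. The product $G$ has one factor omitting each element of $J$, so
\[
\alpha^2\le\E D^2=\E\,DG\le\|D\|_{J,t}\preceq\|D\|_J .
\]
Hence there are bounded $b_j$, for $j\in J$, with
\[
\alpha\preceq\Big|\E\,G\prod_{j\in J}b_j(x_{J-j})\Big|
=\Big|\E\,f(x_{J'})\,b_s(x_K)\prod_{j\in K}g_j(x_{V-j})\,b_j(x_{J-j})\Big|.
\]
If $K=\emptyset$, the right side is at most $\|f\|_{J'}$ and we are done.

Otherwise condition on $x_t=u$. In the link of $u$, the function $fb_s$ depends only on the coordinates in $K$, while $g_jb_j$ omits the coordinate $j$. Theorem \ref{counting} in the link gives $\alpha\preceq\E_u\|fb_s\|^u_K$. Choosing optimal functions for each $u$, we get bounded $h_j$ with
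\[
\alpha\preceq\E\,f(x_{J'})\,b_s(x_{J'-t})\prod_{j\in K}h_j(x_{J'-j})\le\|f\|_{J'} .
\]
By Lemma \ref{link}, $J'$ is characteristic.
\end{proof}

\section{Galleries}\label{galleries}

It remains to find one characteristic set of each size. We do this by extending a simplex to a \emph{gallery}, a chain of simplices in which consecutive members differ in one coordinate.

\subsection{Extending a Gallery}

\begin{lemma}\label{step}
Let $w$ be uniform in $X_V$ and let $s,s'\in V$ be distinct. Let $R$ be a bounded random variable such that $\E(R\mid w)$ is a function of $w_{V-s}$. Let $g_j$, for $j\in V-s$, be bounded functions. Let $w'$ be obtained from $w$ by resampling the coordinate $s'$, and put
\[
R'=R\prod_{j\ne s,s'}g_j(w_{V-j}).
\]
Then there are bounded $h_j$, for $j\in V-s'$, such that
\[
\Big|\E\,R\prod_{j\ne s}g_j(w_{V-j})\Big|^2\le\E\,R'\prod_{j\ne s'}h_j(w'_{V-j})
\]
and
\begin{equation}\label{dual}
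\E(R'\mid w')=\E\Big(\prod_{j\ne s'}h_j(w'_{V-j})\,\Big|\,w'_{V-s'}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $h_s(w_{V-s})=\E(R\mid w)$, and let $h_j=g_j$ for $j\ne s,s'$. Then $\E(R'\mid w)=\prod_{j\ne s'}h_j(w_{V-j})$. Let $D$ be the conditional expectation of this product given $w_{V-s'}=w'_{V-s'}$. Both sides of \eqref{dual} equal $D$. The left side of the inequality is $|\E\,Dg_{s'}|^2$, and the right side is $\E D^2$.
\end{proof}

By \eqref{dual}, the lemma can be applied again with $(w',s',R')$ in place of $(w,s,R)$. Let $s_0,\dots,s_m\in V$ be a word in which consecutive letters differ, and let $J=V-s_0$ be nonempty. Let $w^0$ be uniform in $X_V$, and obtain $w^i$ from $w^{i-1}$ by resampling the coordinate $s_i$. Starting from $R=f(w^0_J)$, we obtain bounded $g_{i,j}$ with
\begin{equation}\label{gallery}
\|f\|_{J,s_0}^{2^m}\le\Big|\E\,f(w^0_J)\prod_{i=0}^m\ \prod_{j\in V\setminus\{s_i,s_{i+1}\}}g_{i,j}(w^i_{V-j})\Big|.
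\end{equation}
For $i=m$ only $s_m$ is excluded from the inner product.

We bound such expectations with the next lemma.

\begin{lemma}\label{fixp}
Let $x_J$ be uniform in $X_J$, let $p$ be a random point, and let $G_1,\dots,G_N$ be bounded random variables. Suppose there is an event $\cE$ of probability $1-O(q^{-1/2})$ such that:
\begin{enumerate}
\item given $\cE$, the law of $(x_J,p)$ is within $O(q^{-1/2})$ in total variation of a law in which $x_J$ is uniform and independent of $p$;
\item each $G_i$ agrees on $\cE$ with a function of $(x_{J-l},p)$, for some $l\in J$ depending on $i$.
\end{enumerate}
Then $|\E f(x_J)\prod_iG_i|\le\|f\|_J+O(q^{-1/2})$ for every bounded $f$.
\end{lemma}

\begin{proof}
Extend the functions in (2) by zero where they are undefined. Condition on $\cE$ and pass to the independent law, at a cost of $O(q^{-1/2})$. Then fix $p$ and group the factors according to $l$.
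\end{proof}

To verify (2), we call a vertex \emph{attached to $l$} if on $\cE$ it is given by a formula in $x_l$ and $p$. Each $x_l$ is attached to $l$. A factor satisfies (2) if, for some $l\in J$, none of its arguments is attached to $l$.

In the next three lemmas, $1,2,\dots$ are types of a chosen factor of $X$, and $Y$ is a set of types from the other factors. The coordinates in $Y$ are never resampled, and we do not display them. They are independent of all the other vertices. A factor in \eqref{gallery} that omits $j\in Y$ satisfies (2) with $l=j$.

\subsection{Projective Factors}

\begin{lemma}\label{projective}
Suppose the chosen factor is projective and has at least $r+1\ge2$ types. Then $J=\{1,\dots,r\}\cup Y$ is characteristic.
\end{lemma}

\begin{proof}
Let $V=\{1,\dots,r+1\}\cup Y$ and use the word $r+1,r,\dots,1$. The gallery has the form
\[
w^i=(x_1,\dots,x_{r-i},\,y_{r-i},\dots,y_r),\qquad 0\le i\le r,
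\]
where $\dim y_l=l+1$. For $1\le l\le r$, the space $y_{l-1}$ is uniform among the $q+1$ spaces of its dimension between $x_{l-1}$ and $y_l$, with $x_0=0$. Put $p=y_0$.

Let $\cE$ be the event that $y_{l-1}\ne x_l$ for $1\le l\le r$. It has probability $1-O(1/q)$. On $\cE$ we have $y_l=x_l+y_{l-1}$, and therefore
\[
y_l=x_l+p,\qquad p\not\subseteq x_r .
\]
The law of $(x_1,\dots,x_r,p)$ given $\cE$ is invariant under the general linear group, so it is uniform on the tuples with $p\not\subseteq x_r$. An independent uniform point lies in $x_r$ with probability at most $1/q$. This gives condition (1) of Lemma \ref{fixp}.

The vertex $y_l$ is attached to $l$ for $l\ge1$. For $i<r$, the coordinates $s_i,s_{i+1}$ of $w^i$ hold $y_{r-i}$ and $x_{r-i}$. For $i=r$, the coordinate $s_r$ holds $p$. Every other coordinate of $w^i$ holds the only vertex of $w^i$ attached to some $l\in J$. Each factor $g_{i,j}$ omits one of these other coordinates, which gives (2).

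Now \eqref{gallery} and Lemma \ref{fixp} give $\|f\|_{J,r+1}\preceq\|f\|_J$, and Lemma \ref{link} applies.
\end{proof}

\subsection{Polar Factors}

A singular subspace cannot be joined to a generic point. So we first intersect it with $p^\perp$, and then add $p$.

\begin{lemma}\label{polar}
Suppose the chosen factor is polar and has at least $r+1\ge2$ types. Then $J=\{2,\dots,r+1\}\cup Y$ is characteristic.
\end{lemma}

\begin{proof}
Let $V=\{1,\dots,r+1\}\cup Y$ and use the word $1,2,\dots,r+1,r,\dots,1$. The gallery has the form
\begin{align*}
w^i&=(z_1,\dots,z_{i+1},\,x_{i+2},\dots,x_{r+1}), &&0\le i\le r-1,\\
w^{r+i}&=(z_1,\dots,z_{r-i},\,y_{r-i},\dots,y_r), &&0\le i\le r,
\end{align*}
where $\dim z_l=l$ and $\dim y_l=l+1$. Put $p=y_0$. Let $\cE$ be the event that
\[
z_l\ne x_l\quad(2\le l\le r),\qquad y_r\not\perp x_{r+1},\qquad y_{l-1}\ne z_l\quad(1\le l\le r).
\]
Each of the conditions on $z_l$ and $y_{l-1}$ fails with probability $1/(q+1)$. The middle condition fails with probability $O(q^{-1/2})$, by Lemma \ref{generic} in $z_r^\perp/z_r$. That lemma applies because, in the hyperbolic case, our convention on types makes the index of this quotient at least $2$.

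On $\cE$ we have $x_{l+1}=x_l+z_l$ for $2\le l\le r$, so $x_{r+1}=x_2+z_r$. We also have $y_l=z_l+p$. Since $z_r\perp x_{r+1}$, the middle condition gives $p\not\perp x_{r+1}$. Since $p\perp z_r$, it follows that $p\not\perp x_2$. Comparing dimensions, we get
\begin{equation}\label{attached}
z_l=x_{l+1}\cap p^\perp,\qquad y_l=(x_{l+1}\cap p^\perp)+p\qquad(1\le l\le r).
\end{equation}
So $z_l$ and $y_l$ are attached to $l+1$.

The isometry group is transitive on the tuples $(x_2,\dots,x_{r+1},p)$ with $p\not\perp x_2$. To see this, choose a vector spanning $p$, and a basis adapted to the flag in which one vector of $x_2$ pairs to $1$ with it and all others are orthogonal to it. Then apply Witt's theorem. So, given $\cE$, the tuple is uniform subject to $p\not\perp x_2$. By Lemma \ref{generic}, this gives condition (1).

In each simplex of the gallery but the last, the two excluded coordinates hold the two vertices attached to a common $l$. In the last, the excluded coordinate holds $p$. Every other coordinate holds the only vertex of that simplex attached to some $l\in J$. This gives (2), and we conclude as before.
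\end{proof}

\subsection{Oriflamme Factors}

Here the two coordinates $x_\pm$ must be moved together, so one step of the gallery is replaced by a square.

\begin{lemma}\label{oriflamme}
Suppose the chosen factor is an oriflamme factor. Then $J=T-1$ is characteristic.
\end{lemma}

\begin{proof}
Let $n\ge4$ be the index, let $r=n-2$, and take $V=T$. Apply Lemma \ref{step} along the word $1,2,\dots,r$, which takes at least one step. We reach a simplex $w=(z_1,\dots,z_r,x_+,x_-)$, a variable $R$, and bounded $g_j$ with
\[
\|f\|_{J,1}\preceq\Big|\E\,R\prod_{j\ne r}g_j(w_{T-j})\Big|.
\]
Here $R$ is the product of $f(x_J)$ and the factors on the earlier simplices. By \eqref{dual},
\begin{equation}\label{H}
H(w_{T-r}):=\E(R\mid w)=\E\Big(\prod_{j\ne r}g_j(w_{T-j})\,\Big|\,w_{T-r}\Big).
\end{equation}

Let $\Phi(a,b)$ be the value of $H\prod_{j\ne r,+,-}g_j$ at $(z_1,\dots,z_r,a,b)$. Given the other coordinates, $x_+$ and $x_-$ are independent. The function $g_+$ does not depend on $x_+$, and $g_-$ does not depend on $x_-$. Let $y_+,y_-$ be conditionally independent copies of $x_+,x_-$. Two applications of Cauchy--Schwarz give
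\[
\|f\|_{J,1}\preceq\E\,\Phi(x_+,x_-)\,\Phi(x_+,y_-)\,\Phi(y_+,x_-)\,\Phi(y_+,y_-).
\]

Let $w'$ be obtained from $(z_1,\dots,z_r,y_+,y_-)$ by resampling the coordinate $r$. By \eqref{H}, we may replace $H$ by $R$ in $\Phi(x_+,x_-)$, and by $\prod_{j\ne r}g_j(w'_{T-j})$ in $\Phi(y_+,y_-)$, without changing the expectation. It then has the form $\E\,R''\prod_{j\ne r}g_j(w'_{T-j})$, where $\E(R''\mid w')$ is a function of $w'_{T-r}$. So we can continue with Lemma \ref{step} along the word $r,r-1,\dots,1$. This passes through the simplices
\begin{equation}\label{last}
(z_1,\dots,z_l,\,y_l,\dots,y_{r-1},\,y_+,y_-),\qquad l=r-1,\dots,0 .
\end{equation}

Put $x_{r+1}=x_+\cap x_-$ and $y_r=y_+\cap y_-$. The spaces $x_l,z_l,y_l$ now have exactly the joint law they had in Lemma \ref{polar}. We use the same $p$ and $\cE$, so condition (1) and the formulas \eqref{attached} hold. On $\cE$, the space $(x_+\cap p^\perp)+p$ is a singular $n$-space that contains $y_r$ and meets $x_+$ in dimension $n-1$. It is therefore $y_-$. Thus $y_-$ is attached to $+$, and likewise $y_+$ is attached to $-$. The vertex $z_r=x_+\cap x_-\cap p^\perp$ counts as attached to both.

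It remains to check (2) for each factor other than $f$.
\begin{itemize}
\item The factors on the simplices before $w$, and on the simplices \eqref{last}, do not involve $z_r$. As in Lemma \ref{polar}, each omits the only vertex of its simplex attached to some $l\in J$.
\item A factor $g_j$ in one of the four copies of $\Phi$ has $j<r$ or $j\in Y$. In the first case none of its arguments is attached to $j+1$, and in the second none is attached to $j$.
\item The two remaining factors are $H(z_1,\dots,z_{r-1},x_+,y_-)$ and $H(z_1,\dots,z_{r-1},y_+,x_-)$. No argument of the first is attached to $-$, and no argument of the second is attached to $+$.
\end{itemize}
Lemma \ref{fixp} now gives $\|f\|_{J,1}\preceq\|f\|_J$.
\end{proof}

\section{All Types are Characteristic}\label{characteristic}

\begin{proof}[Proof of Theorem \ref{counting}]
The set $J=T$ is trivially characteristic, which also settles rank $1$. Let $1\le k<|T|$. By Lemma \ref{exchange}, applied at most $k$ times, it suffices to find one characteristic set of size $k$. Choose a factor of $X$, and let $N$ be its number of types.

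If $N=1$, call its type $t$. Then $x_t$ is independent of the other coordinates, so $\|f\|_{J,t}=\|f\|_J$ whenever $t\notin J$. Lemma \ref{link} shows that every such $J$ is characteristic.

If $N\ge2$ and the factor is projective or polar, let $r+1=\min(N,k+1)$. There is a set $Y$ of $k-r$ types from the other factors. Lemma \ref{projective} or Lemma \ref{polar} gives a characteristic set of size $k$.

Finally, suppose it is an oriflamme factor. Lemma \ref{oriflamme} covers $k=|T|-1$. If $k\le|T|-2$, choose $J\subseteq T\setminus\{+,-\}$ of size $k$. Replacing the pair $(x_+,x_-)$ by the single coordinate $x_+\cap x_-$ changes neither $\|f\|_J$ nor $\|f\|_{J,T\setminus J}$. It produces a building of smaller rank, so $J$ is characteristic by the inductive hypothesis.
\end{proof}

\begin{theorem}\label{regular}
The measure $\mu$ of Section \ref{algebras} has regularity.
\end{theorem}

\begin{proof}
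Let $g$ be $\B_J$-measurable with values in $[0,1]$, and put $f=g-\E(g\mid\B_{<J})$. Like any bounded $\B_J$-measurable function, $f$ agrees almost everywhere with the ultralimit of bounded functions $f_n$ on $X^{(n)}_J$.

The ultralimit of the products attaining $\|f_n\|_J$ is $\B_{<J}$-measurable, so it is orthogonal to $f$. Thus $\|f_n\|_J$ has ultralimit $0$. Since $q_n\to\infty$, Theorem \ref{counting} shows that $\|f_n\|_{J,T\setminus J}$ also has ultralimit $0$. Hence $f$ integrates to $0$ over every set $\bigcap_{j\in J}B_j$ with $B_j\in\B^0_{T-j}$. These sets are closed under intersection and generate $\bigvee_{j\in J}\B_{T-j}$. Therefore $\E(g\mid\bigvee_{j\in J}\B_{T-j})=\E(g\mid\B_{<J})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
We may take $V=T$, since a uniform element of $X$ restricts to a uniform element of $X_V$. Suppose the theorem fails for some $\rho$ and $\epsilon$. Take counterexamples $X^{(n)},A^{(n)}_I$ for $\delta=1/n$. After passing to a subsequence and relabeling, they share the same $T$ and $K$.

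In each counterexample some $x$ has $x_I\in A_I^{(n)}$ for all $I\in K$, so $|X^{(n)}|>n$. A building of given rank over a given field has bounded size, so $q_n\to\infty$.

In the ultraproduct, the sets $A_I^{(n)}$ define $E_I\in\B^0_I$ with $\mu(\bigcap_IE_I)=0$. Theorems \ref{regular} and \ref{uip} give $F_I\in\B^0_I$ with $\mu(E_I\setminus F_I)<\epsilon$ and $\bigcap_IF_I=\emptyset$. Represent $F_I$ by sets $F^{(n)}_I\subseteq X^{(n)}_I$. By \L o\'s's theorem, for some $n$ the sets $L_I=A^{(n)}_I\setminus F_I^{(n)}$ satisfy the conclusion. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Choose $M$ with $m^{2^\rho}\sqrt{\rho/M}<\epsilon/2$. If no $q_0$ works, take counterexamples with $q_n\to\infty$ and pass to the ultraproduct. Theorem \ref{regular} and Lemma \ref{sampling} give colorings of $[M]^T$ whose joint law is within $\epsilon/2$ of the limiting joint law. They then model some counterexample to within $\epsilon$, a contradiction.
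\end{proof}

\section{Conclusion}

The argument leaves out the exceptional buildings $F_4$, $E_6$, $E_7$ and $E_8$. The exchange lemma uses only the theorem for links, so what is missing there is one characteristic set of each size. We expect the results to hold in every finite spherical building.

Our constants deteriorate with the rank, and Corollary \ref{sparse} needs the rank to grow as $\gamma$ shrinks. It would be interesting to know whether the constants in Theorem \ref{counting} can be made independent of the rank when only a bounded number of types are involved. That would give much smaller degrees, and it would be a step toward a counting lemma of every uniformity in hypergraphs of bounded degree.

\begin{thebibliography}{99}
\bibitem{BM} M. Bafna and D. Minzer, Characterizing direct product testing via coboundary expansion, \emph{STOC} 2024.
\bibitem{BRRS} A. Basu, C. Reiher, V. R\"odl and M. Schacht, Regularity method for hypergraphs with $4$-cycle-free links, arXiv:2608.24740.
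\bibitem{Con} D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.
\bibitem{CFSZ} D. Conlon, J. Fox, B. Sudakov and Y. Zhao, The regularity method for graphs with few $4$-cycles, \emph{J. London Math. Soc.} 104 (2021).
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, A relative Szemer\'edi theorem, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{CG} D. Conlon and W. T. Gowers, Combinatorial theorems in sparse random sets, \emph{Ann. of Math.} 184 (2016).
\bibitem{DD1} Y. Dikstein and I. Dinur, Coboundary and cosystolic expansion without dependence on dimension or degree, arXiv:2304.01608.
\bibitem{DD2} Y. Dikstein and I. Dinur, Agreement theorems for high dimensional expanders in the low acceptance regime: the role of covers, \emph{STOC} 2024.
\bibitem{ES} G. Elek and B. Szegedy, A measure-theoretic approach to the theory of dense hypergraphs, \emph{Adv. Math.} 231 (2012).
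\bibitem{Gow} W. T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, \emph{Ann. of Math.} 166 (2007).
\bibitem{Gro} M. Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{HR} M. Hopkins and A. Ray, A simple sub-polynomial degree coboundary expander, arXiv:2605.22173.
\bibitem{LMM} A. Lubotzky, R. Meshulam and S. Mozes, Expansion of building-like complexes, \emph{Groups Geom. Dyn.} 10 (2016).
\bibitem{NRS} B. Nagle, V. R\"odl and M. Schacht, The counting lemma for regular $k$-uniform hypergraphs, \emph{Random Structures Algorithms} 28 (2006).
\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem, \emph{Invent. Math.} 238 (2024).
\bibitem{RS} V. R\"odl and J. Skokan, Regularity lemma for $k$-uniform hypergraphs, \emph{Random Structures Algorithms} 25 (2004).
\bibitem{Tao} T. Tao, A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma, \emph{J. Anal. Math.} 103 (2007).
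\bibitem{Tay} D. E. Taylor, \emph{The Geometry of the Classical Groups}, Heldermann, 1992.
\bibitem{Tow} H. Towsner, An analytic approach to sparse hypergraphs: hypergraph removal, \emph{Discrete Analysis} 2018:3.
\end{thebibliography}

\end{document}
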